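# Invariance of white noise for the modified KdV equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global dynamics for the real modified KdV equation on the circle with white noise initial data, and prove that white noise is invariant. The result holds in both the focusing and the defocusing case, for noise of any strength. Following Bringmann, Killip and Vişan, we control the difference of two commuting flows. There is no local smoothing on the circle, so we use a microscopic conservation law and the maximum principle in the spectral parameter.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, $\langle f\rangle=\int_0^1f$, and $\sigma\in\mathbb R\setminus\{0\}$. We study real solutions of
$$u_t+u_{xxx}=6\sigma\big(u^2-\langle u^2\rangle\big)u_x. \tag{1}$$
This is mKdV in a moving frame: $v=u(t,x+6\sigma\langle u^2\rangle t)$ solves $v_t+v_{xxx}=6\sigma v^2v_x$. Since the equation is Hamiltonian and conserves $\langle u^2\rangle$, white noise is expected to be invariant.

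### Previous results

Bourgain proved local well-posedness in $H^{1/2}$ and invariance of the Gibbs measure [1, 2]. Unconditional uniqueness holds in $H^{1/3}$ [12]. Global well-posedness in $L^2$ is due to Kappeler–Topalov [7] for $\sigma>0$ and to Forlano [4] for both signs. Below $L^2$, the equation in the fixed frame is ill-posed [11]. For $\sigma>0$, Kappeler–Molnar [6] proved that (1) is locally well-posed in $\mathcal FL^p$, $2<p<\infty$. White noise lies in none of these spaces, nor in the scaling-critical spaces $H^{-1/2}$ and $\mathcal FL^\infty$.

Invariance of white noise is known for KdV [16, 13, 8] and for the fourth-order NLS [15]. The recent preprint [18], which we do not use, treats the cubic NLS with white noise data. For mKdV, the best result we know is that of Oh, Quastel and Valkó [14]: white noise is a weak limit of invariant measures. They point out that this yields neither a flow nor invariance. We prove both.

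### The result

Let $\xi$ be real white noise on $\mathbb T$, with or without its zero Fourier mode; the proof covers both conventions. For $0<\varepsilon\le1$ put
$$\xi_\varepsilon=(1-\varepsilon^2\partial^2)^{-1/2}\xi,$$
and let $\nu_\varepsilon$ be its law. Almost surely $\xi_\varepsilon\in C(\mathbb T)\cap H^{2/5}$. Let $u_\varepsilon\in C(\mathbb R;H^{1/3})$ solve (1) with data $\xi_\varepsilon$.

Fix $0<\alpha<\frac12$. Let $X$ be the completion of $C(\mathbb T;\mathbb R)$ in the norm
$$\|q\|_\alpha=\sup_{x,\ 0<h\le1}h^{-\alpha}\Big|\int_x^{x+h}q\Big|.$$
This separable space embeds in $H^{-s}$ for $s>1-\alpha$. Since $\mathbb E|\int_x^{x+h}(\xi_\varepsilon-\xi)|^2\lesssim\min(h,\varepsilon)$, Kolmogorov's criterion gives $\xi_\varepsilon\to\xi$ in $X$ in probability.

**Theorem.** *For every $\sigma\ne0$ there is a Borel map $q\mapsto(\Phi_tq)_{t\in\mathbb R}$ from $X$ to $C(\mathbb R;X)$ with the following properties.*

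1. *For every $t_*>0$, $u_\varepsilon\to(\Phi_t\xi)_t$ in probability in $C([-t_*,t_*];X)$ as $\varepsilon\to0$.*
2. *For every $t$, $\Phi_t\xi$ is a white noise.*
3. *For all $s,t$, almost surely $\Phi_s\Phi_t\xi=\Phi_{s+t}\xi$.*
4. *The same limit results from any random data $\eta_\varepsilon\in C(\mathbb T)\cap H^{2/5}$ such that $\eta_\varepsilon\to\xi$ in $X$ in probability and $\|\mathrm{law}(\eta_\varepsilon)-\nu_\varepsilon\|_{TV}\to0$.*
5. *Almost surely, the discriminant $\Delta(z;\Phi_t\xi)$ defined in Section 2 is independent of $t$. The flow is not the linear Airy flow.*

As in [3, 9], solutions are understood as limits of more regular solutions. We make no claim about regularizations outside part 4, such as sharp Fourier truncation.

### Method

The method of commuting flows [9] approximates an integrable equation by regularized flows $\Phi^\kappa$ that commute with it. Bringmann–Killip–Vişan [3] control the difference flow by local smoothing, obtained by localizing a microscopic conservation law, which bounds the time integral of a current by a density. Harrop-Griffiths–Killip–Vişan [5] carried this out for mKdV on the line.

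On the circle a similar bound holds up to the spatial mean of the current. We design the flows so that this mean nearly cancels in $\Phi^{2\kappa}_t\Phi^\kappa_{-t}$ (Section 4). The conservation law then bounds the transfer matrix in time at large complex spectral parameters. The maximum principle carries the bound to parameter zero, where that matrix records the change in the solution (Section 5).

We also borrow the interpolating Gibbs measures of [14] and Bourgain's invariant measure argument [2]. Commuting flows were applied to white noise for KdV in [8]. For transfer matrices as cocycles over integrable flows, see [17].

Apart from standard tools, the construction uses one external theorem, due to Molinet–Pilod–Vento [12]: *for either sign, real distributional solutions of periodic mKdV in $C_tH^{1/3}$ are determined by their initial data.*

## 2. The commuting flows

Potentials $q$ are real, periodic and continuous unless stated otherwise. Put
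$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\\sigma&0\end{pmatrix},\qquad U(z)=\tfrac z2J+qS.$$
Let $M(x;z)$ be the transfer matrix of $\psi'=U\psi$ from $x$ to $x+1$. Write $\Delta(z)=\operatorname{tr}M$ and $M^\circ=M-\frac\Delta2I$. Then $M'=[U,M]$ and $M(-z)=SM(z)S^{-1}$.

If $\vartheta'=q$, the Doss–Sussmann substitution $\psi=e^{\vartheta S}\chi$ gives
$$\chi'=\tfrac z2Je^{2\vartheta S}\chi. \tag{2}$$
Hence $q\mapsto M(\cdot\,;z)\in C(\mathbb T)$ extends to $X$. It is Lipschitz on bounded sets, locally uniformly in $z$.

### 2.1. Isospectral flows

For $\mu>0$ define
$$Y_\mu=M_{12}(\mu)-M_{12}(-\mu),\qquad V_\mu(z)=\frac{M^\circ(\mu)}{\mu-z}+\frac{M^\circ(-\mu)}{\mu+z}.$$
From $M'=[U,M]$ and $\delta\Delta/\delta q=\operatorname{tr}(SM)$ we obtain
$$V_\mu'-[U(z),V_\mu]=Y_\mu S,\qquad \sigma\mu Y_\mu=\Big(\frac{\delta\Delta(\mu)}{\delta q}\Big)', \tag{3}$$
$$(M^\circ_{11})'=-\sigma qY_\mu,\qquad Y_\mu''=\mu^2Y_\mu-4(qM_{11}^\circ)', \tag{4}$$
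where $M^\circ_{11}=M^\circ_{11}(\mu)$. Integrating by parts, these give
$$\langle Y_\mu\rangle=\langle qY_\mu\rangle=0,\qquad \langle(-q''+2\sigma q^3)Y_\mu\rangle=0\quad\text{for smooth }q. \tag{5}$$

The map $Y_\mu:L^2\to H^1$ is smooth, and it is bounded and Lipschitz on bounded sets. By (5), $q_t=Y_\mu(q)$ therefore defines a global flow on $L^2$, which preserves $C(\mathbb T)$.

The first identity in (3) says that $\psi_x=U\psi$ and $\psi_t=V_\mu\psi$ are compatible along this flow. So $\Delta$ is conserved. By the second identity the flows are Hamiltonian for the bracket $\langle\frac{\delta F}{\delta q}\partial\frac{\delta G}{\delta q}\rangle$, and their Hamiltonians Poisson commute. Thus they commute with each other and with translations.

Call a flow *admissible* if it has the form
$$q_t=\beta q'+\sum_n\lambda_nY_{\mu_n}(q),$$
with a finite sum and with $\beta,\lambda_n$ real Borel functions of $\Delta(\cdot\,;q)$. This means that we run the $Y_{\mu_n}$ flows for times $\lambda_nt$ and translate by $\beta t$. Admissible flows are groups, and they commute.

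Along an admissible orbit put $V=\beta U+\sum\lambda_nV_{\mu_n}$. There is a $C^1$ solution of
$$\Xi_x=U\Xi,\qquad \Xi_t=V\Xi,\qquad \Xi(0,0)=I. \tag{6}$$
Indeed, solve the system with $\beta=0$ and evaluate at $(t,x+\beta t)$. The matrix $\Xi$ is analytic in $z\ne\pm\mu_n$ and has determinant one. By periodicity,
$$M(t,x)=\Xi(t,x)M(0,0)\Xi(t,x)^{-1}. \tag{7}$$

**Lemma 1.** *Admissible flows preserve the measure $d\pi_\varepsilon=e^{-\sigma\varepsilon^2\langle q^4\rangle/2}d\nu_\varepsilon$.*

This measure may be infinite, but it is finite on bounded subsets of $L^4$.

*Proof.* Let $\Pi$ project to frequencies $|k|\le N$, and consider $q_t=\Pi Y_\mu(\Pi q)$. This fixes the high modes. On the low modes $p=\Pi q$ it is Hamiltonian, so it preserves Lebesgue measure. It also preserves $\langle p\rangle$ and $\langle p^2\rangle$.

Let $H(p)=\frac12\langle p'^2+\sigma p^4\rangle$. By (5),
$$\tfrac d{dt}H(p)=-2\sigma\langle p^3(1-\Pi)Y_\mu(p)\rangle=O(N^{-1/2})$$
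on bounded subsets of $L^4$. So the low-mode density $\exp(-\frac12\langle p^2\rangle-\varepsilon^2H(p))$ changes by a factor $1+O(N^{-1/2})$.

The truncated and full flows displace $q$ by an amount bounded in $H^1$ in terms of $t$ and $\|q\|_{L^2}$. By Gronwall's inequality, the former converges pointwise to the latter in $L^4$. Testing against bounded continuous functions with bounded support in $L^4$, dominated convergence gives invariance under the $Y_\mu$ flow.

Translations also preserve $\pi_\varepsilon$. If $\beta,\lambda_n$ take countably many values, partition the phase space into the invariant sets on which they are constant. In general, restrict to invariant sets on which the coefficients and $\|q\|_{L^2}$ are bounded, approximate the coefficients uniformly, and use the same test functions. ∎

### 2.2. Floquet solutions

For $\operatorname{Re}\zeta\neq0$ set
$$R_\zeta=(\zeta+\partial)^{-1},\qquad \ell_\zeta=R_\zeta q,\qquad \Lambda=|\zeta|/|\operatorname{Re}\zeta|.$$
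The norm of $R_\zeta$ on each $L^p$ is at most $|\operatorname{Re}\zeta|^{-1}$. Let $\mathfrak s(v)=\sinh(2\sqrt\sigma v)/(2\sqrt\sigma)$.

Suppose that $\Lambda\|\ell_{\pm\zeta}\|_\infty^2$ is sufficiently small. Then $v\mapsto\ell_\zeta-\zeta R_\zeta(\mathfrak s(v)-v)$ is a contraction on $\|v\|_\infty\le2\|\ell_\zeta\|_\infty$. Its fixed point is periodic and satisfies
$$v_\zeta'=q-\zeta\mathfrak s(v_\zeta),\qquad \|v_\zeta-\ell_\zeta\|_\infty\lesssim\Lambda\|\ell_\zeta\|_\infty^3. \tag{8}$$

Put $m_\zeta=\tanh(\sqrt\sigma v_\zeta)/\sqrt\sigma$, $a=a_\zeta=\sigma m_\zeta$, and $b=m_{-\zeta}$. Then
$$a'=\sigma q-\zeta a-qa^2,\qquad b'=q+\zeta b-\sigma qb^2, \tag{9}$$
$$qa=\big(\log\cosh(\sqrt\sigma v_\zeta)\big)'+\zeta\sinh^2(\sqrt\sigma v_\zeta). \tag{10}$$
Define
$$\rho(\zeta)=\langle qa_\zeta\rangle,\qquad P(\zeta)=\zeta+2\rho(\zeta).$$
Both are odd in $\zeta$, because $(\log(1-ab))'=-qa-\sigma qb$.

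By (9), $(1,a)^T$ and $(b,1)^T$ are eigenvectors of $M$, with eigenvalues $e^{P/2}$ and $e^{-P/2}$. Hence $\Delta=2\cosh(P/2)$ and $M^\circ=\sinh(P/2)\,G$, where
$$G_{11}=-G_{22}=1+\gamma,\qquad G_{12}=-g,\qquad g=\frac{2b}{1-ab},\qquad \gamma=ag.$$
The function $\gamma$ is even in $\zeta$. From (9) and $\partial_\zeta\Delta=\frac12\langle\operatorname{tr}JM\rangle$,
$$\partial_xg=\zeta g+2q(1+\gamma),\qquad P'(\zeta)=1+\langle\gamma\rangle. \tag{11}$$

### 2.3. The regularized flows

Let $\kappa$ be a large power of two, and set $\mu_n=n\kappa$ for $1\le n\le10$. Where $\Delta(\mu)>2$ and $\mu>0$, define $P(\mu)=2\operatorname{arccosh}(\Delta(\mu)/2)$. This agrees with Section 2.2 wherever we use both definitions. Write $P_n=P(\mu_n)$ and $P_n'=P'(\mu_n)$.

Let $\Omega_\kappa$ be the set of $q$ such that, for all $n$,
$$\Delta(\mu_n)>2,\qquad |P_n-\mu_n|<\kappa/4,\qquad |P_n'-1|<1/2.$$
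On $\Omega_\kappa$ define $\beta$ and $B_n$ by the partial fraction expansion
$$F_\kappa(\zeta):=-\zeta^3+\zeta^3\prod_{n=1}^{10}\frac{\zeta^2}{\zeta^2-P_n^2}=\beta\zeta+\sum_n\frac{B_n\zeta}{P_n^2-\zeta^2}.$$
Scaling and Taylor expansion at zero give
$$|\beta|\lesssim\kappa^2,\qquad |B_n|\lesssim\kappa^4,\qquad \beta+\sum\frac{B_n}{P_n^2}=0,\qquad \sum\frac{B_n}{P_n^4}=-1. \tag{12}$$

Let $\Phi^\kappa$ be the admissible flow with this $\beta$ and with $\lambda_n=B_n/(4P_n'\sinh(P_n/2))$. Off $\Omega_\kappa$ let it be the identity. Where Section 2.2 applies, its matrix $V$ is
$$V^\kappa=\beta U+\sum_n\frac{B_n}{4P_n'}\sum_{\mu=\pm\mu_n}\frac{G(\mu)}{\mu-z}. \tag{13}$$
By (11), its equation is
$$\begin{aligned}q_t&=\beta q'-\sum_n\frac{B_n}{4P_n'}(g_{\mu_n}+g_{-\mu_n})\\&=\beta q'+\sum_n\frac{B_n}{P_n'}\,\partial(\mu_n^2-\partial^2)^{-1}\big[q(1+\gamma_{\mu_n})\big].\end{aligned} \tag{14}$$

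**Lemma 2.** *If $q_0\in C(\mathbb T)\cap H^{2/5}$, then as $\kappa\to\infty$, $\Phi^\kappa_tq_0$ converges in $C([-t_*,t_*];H^{1/3})$ to the solution of (1) with data $q_0$.*

*Proof.* Let $\mathcal K$ be the set of continuous $q$ with the same discriminant as $q_0$ and the same mass $e=\langle q_0^2\rangle$. For large real $|\zeta|$ we have $\|\ell_\zeta\|_\infty\lesssim|\zeta|^{-1/2}$ uniformly on $\mathcal K$, so Section 2.2 applies. From $m_\zeta=\ell_\zeta-\sigma R_\zeta(qm_\zeta^2)$ we get
$$e-\frac{\zeta\rho(\zeta)}\sigma=\sum_k\frac{k^2|\hat q_k|^2}{\zeta^2+k^2}+O(|\zeta|^{-1}).$$
The left side is constant on $\mathcal K$. As in [10], integrate against $\zeta^{-1/5}d\zeta$ over $[\zeta_0,\infty)$. This shows that $\mathcal K$ is bounded in $H^{2/5}$, hence precompact in $H^{1/3}$ and in $L^4$.

Since $\zeta R_\zeta$ is an approximate identity, $\zeta m_\zeta\to q$ in $L^4$ as $\zeta\to\pm\infty$, uniformly on $\mathcal K$. Therefore $\zeta\rho\to\sigma e$, and $\zeta^2\gamma\to-2\sigma q^2$ in $L^2$. In particular,
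$$\frac{P_n^2}{P_n'\mu_n^2}=1+\frac{6\sigma e}{\mu_n^2}+o(\kappa^{-2}).$$
The right side of (14) is the derivative of
$$\Big(\beta+\sum_n\frac{B_n}{P_n'\mu_n^2}\Big)q+\sum_n\frac{B_n}{P_n'\mu_n^4}\,\frac{\mu_n^2}{\mu_n^2-\partial^2}\big[q''+\mu_n^2\gamma_{\mu_n}q\big].$$
By (12), this converges to $-6\sigma eq-q''+2\sigma q^3$ in $H^{-3}$, uniformly on $\mathcal K$.

By Arzelà–Ascoli, the orbits are precompact in $C_tH^{1/3}$. Every limit point has constant mass and solves (1). Uniqueness [12], applied in the fixed frame, finishes the proof. ∎

## 3. Good potentials

Fix $t_*$, and fix $\tau>0$ sufficiently small in terms of $\alpha$. From now on $\kappa$ is large in terms of $\sigma,\alpha,\tau,t_*$. **All constants are independent of $\varepsilon$.** We write $\tilde O(Q)$ for $O(\kappa^{C\tau}Q)$, where $C$ is an absolute constant. Set
$$y=\kappa^{9/10},\qquad \Gamma=\{z:|\operatorname{Re}z|=y,\ |\operatorname{Im}z|\le y\log^2\kappa\},$$
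$$\mathcal Z=\Gamma\cup\{\pm\kappa,\pm2\kappa,\dots,\pm20\kappa\}.$$

Expectations below are with respect to $\nu_\varepsilon$. For $r=1,2$, let $\mathcal G(r)$ be the translation-invariant set of $q$ satisfying two conditions.

**(G1)** $\|q\|_{1/2-\tau}\le r\kappa^\tau$.

**(G2)** For $d\in\{2,4\}$, all $\zeta_i\in\mathcal Z$, and all intervals $I$ of length at most one,
$$\Big|\int_I\big(\ell_{\zeta_1}\cdots\ell_{\zeta_d}-\mathbb E[\ell_{\zeta_1}\cdots\ell_{\zeta_d}]\big)\Big|\le r\kappa^\tau y^{-(d+1)/2}.$$

**Lemma 3.** *For every $A$, $\nu_\varepsilon(\mathcal G(1)^c)\le C_A\kappa^{-A}$.*

*Proof.* Let $c_k=\mathbb E|\hat q_k|^2\in[0,1]$, for $k\in2\pi\mathbb Z$. Since $\mathbb E|\int_x^{x+h}q|^2\le h$, Kolmogorov's criterion bounds every moment of $\|q\|_{1/2-\tau}$. This handles (G1).

Next, $\overline{\ell_\zeta}=\ell_{\bar\zeta}$, and
$$\mathbb E[\ell_\zeta(x)\ell_{\zeta'}(0)]=\sum_k\frac{c_ke^{ikx}}{(\zeta+ik)(\zeta'-ik)}. \tag{15}$$
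For $\zeta,\zeta'\in\mathcal Z$, this function is $O(y^{-1})$ in $L^\infty$ and $O(y^{-3/2})$ in $L^2$.

Expand the variance of the integral in (G2) by Wick's formula. Because $d$ is even, each contributing pairing has at least two pairs joining the two spatial points. The variance is therefore $O(y^{-(d-2)}y^{-3})=O(y^{-d-1})$.

By hypercontractivity, for fixed $\zeta_i$ and $I$ the bound with $r=\frac12$ fails with probability $O(\kappa^{-A})$, for every $A$. Under (G1), the integral is Lipschitz in the $\zeta_i$ and in the endpoints of $I$, with a constant polynomial in $\kappa$. This follows from $\partial_\zeta\ell_\zeta=-R_\zeta\ell_\zeta$ and (16) below. A union bound over a net of polynomial size completes the proof. ∎

For $\operatorname{Re}\zeta>0$,
$$\ell_\zeta(x)=\zeta\int_0^\infty e^{-\zeta h}\Big(\int_{x-h}^xq\Big)dh,$$
and a similar formula holds for $\operatorname{Re}\zeta<0$. So (G1), (8) and (10) imply, for $\zeta\in\mathcal Z\cup\{\pm\kappa^{1/15}\}$,
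$$\|\ell_\zeta\|_\infty+\|m_\zeta\|_\infty=\tilde O(|\zeta|^{-1/2}),\quad \|v_\zeta-\ell_\zeta\|_\infty=\tilde O(|\zeta|^{-3/2}),\quad \rho(\zeta)=\tilde O(1). \tag{16}$$
In particular, (G1) implies $q\in\Omega_\kappa\cap\Omega_{2\kappa}$.

## 4. The mean current

For real $\mu\in\mathcal Z$ and $z\in\Gamma$, set
$$j(\mu,z)=\frac{G_{11}(\mu)+G_{12}(\mu)a_z}{\mu-z}.$$
These are the building blocks of the current associated with the density $qa_z$.

**Proposition 4.** *For $q\in\mathcal G(2)$,*
$$\langle j(\mu,z)+j(-\mu,z)\rangle=\frac{2P'(\mu)P(z)}{P(\mu)^2-P(z)^2}+\tilde O(\kappa^{-1}y^{-5/2}).$$

*Proof.* **An exact identity.** Write $A=a_z$, and evaluate $a,b,g,\gamma$ at $\mu$. By (9) and (11), the identity $\langle(gA)'\rangle=0$ reads
$$-(\mu-z)\langle gA\rangle=2\rho(z)+\sigma\langle qg\rangle+2\langle q\gamma A\rangle-\langle qgA^2\rangle.$$
Also $g=2b+\gamma b$ and $\sigma\langle qb\rangle=-\rho(\mu)$. With $D=2\rho(\mu)-2\rho(z)$, we obtain
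$$\langle j(\mu,z)\rangle=\frac{P'(\mu)}{\mu-z}+\frac{E-D}{(\mu-z)^2}, \tag{17}$$
where
$$E=\sigma^2\big\langle qg\,(m_\mu m_{-\mu}+2m_\mu m_z-m_z^2)\big\rangle.$$

**Reduction to a Gaussian mean.** Let $(\zeta_1,\zeta_2,\zeta_3)=(\mu,-\mu,z)$, $v=(v_{\zeta_i})_i$, and $\ell=(\ell_{\zeta_i})_i$. Then $E=\langle qf(v)\rangle$, where $f$ is a fixed odd analytic function near $0\in\mathbb C^3$. Its leading term is
$$f_3(v)=2\sigma^2v_2(v_1v_2+2v_1v_3-v_3^2).$$
Define
$$K(v)=\int_0^{v_1}f\big(v-\theta(1,1,1)\big)\,d\theta.$$
Then $\sum_i\partial_iK=f$, and $K=K_4+O(|v|^6)$ with $K_4$ a quartic form. Using $\langle K(v)'\rangle=0$, (8) and (16),
$$E=\sum_i\zeta_i\langle\mathfrak s(v_i)\partial_iK(v)\rangle=\sum_i\zeta_i\langle\ell_i\,\partial_iK_4(\ell)\rangle+\tilde O(\kappa y^{-3}).$$
By (G2), the last sum is within $\tilde O(\kappa y^{-5/2})$ of its expectation. It also equals $\langle qf_3(\ell)\rangle$, because $\ell_i'=q-\zeta_i\ell_i$. Thus
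$$E=\mathbb E[qf_3(\ell)]+\tilde O(\kappa y^{-5/2}). \tag{18}$$

**Computing the mean.** Put
$$s_\zeta=\mathbb E[q\ell_\zeta]=\sum_k\frac{c_k\zeta}{\zeta^2+k^2},\qquad s'_\zeta=\partial_\zeta s_\zeta,\qquad d_\pm=\frac{s_\mu\pm s_z}{\mu\pm z}.$$
The function $s$ is odd. On $\mathcal Z$ it is $\tilde O(1)$, and $s_\mu'=O(\kappa^{-1})$. By (15),
$$\mathbb E\ell_\zeta^2=s_\zeta/\zeta,\qquad \mathbb E[\ell_\mu\ell_{-\mu}]=s'_\mu,\qquad \mathbb E[\ell_{\pm\mu}\ell_z]=d_\pm.$$
Wick's formula gives
$$\begin{aligned}
\mathbb E[q\ell_\mu\ell_{-\mu}^2]&=s_\mu^2/\mu-2s_\mu s_\mu',\\
\mathbb E[q\ell_\mu\ell_{-\mu}\ell_z]&=s_\mu d_--s_\mu d_++s_zs_\mu',\\
\mathbb E[q\ell_{-\mu}\ell_z^2]&=-s_\mu s_z/z+2s_zd_-.
\end{aligned}$$
Combining these,
$$\mathbb E[qf_3(\ell)]=4\sigma^2(s_\mu-s_z)(d_--s_\mu')+(\mu-z)^2\,\omega(\mu,z), \tag{19}$$
where
$$\omega(\mu,z)=\frac{2\sigma^2s_\mu}{\mu^2-z^2}\Big(\frac{s_z}z-\frac{s_\mu}\mu\Big)$$
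is odd in $\mu$.

By (10), (16) and (G2),
$$\rho(\zeta)=\sigma s_\zeta+\tilde O(\kappa y^{-3/2})\quad(\zeta\in\mathcal Z),\qquad \langle\gamma\rangle=2\sigma s'_\mu+\tilde O(y^{-3/2}).$$
So the first term on the right of (19) equals $D^2/(\mu-z)-\langle\gamma\rangle D+\tilde O(y^{-3/2})$. Insert this and (18) into (17), and recall that $P'(\mu)=1+\langle\gamma\rangle$. We find
$$\langle j(\mu,z)\rangle=\frac{P'(\mu)}{\mu-z}-\frac{P'(\mu)D}{(\mu-z)^2}+\frac{D^2}{(\mu-z)^3}+\omega(\mu,z)+\tilde O(\kappa^{-1}y^{-5/2}).$$
Since $P(\mu)-P(z)=\mu-z+D$, the first three terms equal
$$\frac{P'(\mu)}{P(\mu)-P(z)}+\tilde O(\kappa^{-4}).$$
Adding the formulas for $\mu$ and $-\mu$ cancels $\omega$ and proves the claim. ∎

Now consider the difference flow
$$\Psi_t=\Phi_t^{2\kappa}\Phi^\kappa_{-t},\qquad V=V^{2\kappa}-V^\kappa,\qquad j=V_{11}+V_{12}a_z.$$
A term $\beta U$ in $V$ contributes $\beta P(z)/2$ to $\langle j\rangle$. Hence (12), (13) and Proposition 4 give
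$$\langle j\rangle=\tfrac12(F_{2\kappa}-F_\kappa)(P(z))+\tilde O(\kappa^3y^{-5/2}).$$
The first term is $\tilde O(y^{23}\kappa^{-20})=\tilde O(\kappa^{7/10})$, and the second is $\tilde O(\kappa^{3/4})$. For small $\tau$ we conclude that
$$|\langle j\rangle|\le\kappa^{4/5}\qquad(q\in\mathcal G(2),\ z\in\Gamma). \tag{20}$$
What matters is that this is smaller than $y$ by a power of $\kappa$.

## 5. The difference flow

**Proposition 5.** *There is $c>0$ such that, if $\Psi_tq\in\mathcal G(2)$ for all $|t|\le t_*$, then*
$$\sup_{|t|\le t_*}\|\Psi_tq-q\|_\alpha\le\kappa^{-c}.$$

*Proof.* Let $\Xi$ solve (6) along the orbit. Fix $x$, and set
$$T(t,t';z)=\Xi(t,x;z)\,\Xi(t',x;z)^{-1}.$$
This matrix is analytic for $|z|<\kappa$ and has determinant one. All bounds below are uniform in $x$.

**Step 1: the localized conservation law.** Let $z\in\Gamma$. By (16), $(1,a_z)^T$ spans the expanding eigenspace of $M$ when $\operatorname{Re}z>0$, and the contracting one when $\operatorname{Re}z<0$. By (7), therefore,
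$$\Xi(t,x)\,(1,a_z(0,0))^T=\psi(t,x)\,(1,a_z(t,x))^T$$
for a nonvanishing scalar $C^1$ function $\psi$. It satisfies
$$\partial_x\log\psi=\tfrac z2+qa_z,\qquad \partial_t\log\psi=j.$$
This is the conservation law $\partial_t(qa_z)=\partial_xj$.

Let $Z$ be the mean-zero periodic primitive of $qa_z-\langle qa_z\rangle$. Integrating the conservation law gives
$$\int_{t'}^tj(s,x)\,ds=Z(t,x)-Z(t',x)+\int_{t'}^t\langle j\rangle\,ds. \tag{21}$$
By (10), (16) and (G2), $\|Z\|_\infty=\tilde O(y^{-1/2})$, which is at most $1$. If $|t-t'|\le\kappa^{-4/5}$, then (20) shows that (21) has modulus at most $3$.

In the eigenbases of $M$ at times $t'$ and $t$, the matrix $T$ is diagonal. Its first entry is the exponential of (21). Both eigenvector matrices are $I+o(1)$, and $\det T=1$. Consequently
$$\|T(t,t';z)\|\le C\qquad(z\in\Gamma,\ |t-t'|\le\kappa^{-4/5}). \tag{22}$$

**Step 2: the maximum principle.** Let $\mathcal R$ be the rectangle whose vertical sides form $\Gamma$. On $\mathcal R$, for the same $t,t'$, we have the crude bound $\log\|T\|\le\kappa^4$.

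To see this, factor $T$ as in the construction of (6). The part of $V$ other than the translation term is $O(\kappa^3)$ by (13). The translation contributes a spatial transfer matrix over a distance $O(\kappa^2)$. By (2) and (G1), the transfer matrix across an interval of length at most $1/\kappa$ is bounded. So each of the two factors has norm at most $e^{C\kappa^3}$.

The harmonic function
$$h(z)=\cos(\operatorname{Re}z/y)\cosh(\operatorname{Im}z/y)$$
is positive on $\mathcal R$ and at least $\frac12\cosh(\log^2\kappa)$ on its horizontal sides. Since $\log\|T\|$ is subharmonic,
$$\log\|T(t,t';z)\|\le\log C+\frac{2\kappa^4h(z)}{\cosh(\log^2\kappa)}\qquad(z\in\mathcal R).$$
Thus $\|T\|\le2C$ on the disc $|z|\le y$. At $z_0=\kappa^{1/15}$, Cauchy's estimate yields
$$T(t,t';0)^{-1}T(t,t';z_0)=I+O(z_0/y)\qquad(|t-t'|\le\kappa^{-4/5}). \tag{23}$$

**Step 3: summing over time.** We have $U(0)=qS$. Also
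$$V_\mu(0)=\mu^{-1}\big(M^\circ(\mu)+SM^\circ(\mu)S^{-1}\big)$$
is real and traceless and commutes with $S$, so it is a real multiple of $S$. Hence
$$T(t,0;0)=e^{\phi(t,x)S},\qquad \phi(0,x)=0,\qquad \partial_x\phi=\Psi_tq-q,$$
with $\phi$ real and continuous.

Suppose that $|\sigma|^{1/2}|\phi(\cdot,x)|\le1$ between times $0$ and $t$. Put $Q(t)=e^{-\phi(t,x)S}T(t,0;z_0)$. By (23), a time step of length at most $\kappa^{-4/5}$ multiplies $Q$ on the left by $I+O(z_0/y)$. There are $O(\kappa^{4/5})$ steps, and $\kappa^{4/5}z_0/y=\kappa^{-1/30}$. Therefore
$$T(t,0;z_0)=e^{\phi S}+O(\kappa^{-1/30}).$$

As in Step 1, this matrix sends $(1,a_{z_0}(0,x))^T$ to a multiple of $(1,a_{z_0}(t,x))^T$. Since $a_{z_0}=\tilde O(\kappa^{-1/30})$, its $(2,1)$ entry is $\tilde O(\kappa^{-1/30})$. The $(2,1)$ entry of $e^{\phi S}$ is $\sqrt\sigma\sinh(\sqrt\sigma\phi)$, whose modulus is comparable to $|\phi|$ under our assumption. It follows that
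$$|\phi(t,x)|\le\kappa^{-1/40}.$$
By continuity, the assumption and this conclusion hold for all $|t|\le t_*$.

Together with (G1), this gives
$$\Big|\int_x^{x+h}(\Psi_tq-q)\Big|\le\min\big(2\kappa^{-1/40},\,4\kappa^\tau h^{1/2-\tau}\big).$$
Interpolating proves the proposition, since $\tau$ is small in terms of $\frac12-\alpha$. ∎

## 6. Orbits remain good

Put $W(q)=\frac12|\sigma|\varepsilon^2\langle q^4\rangle$, so that $d\pi_\varepsilon=e^{\mp W}d\nu_\varepsilon$. The next lemma lets us treat both signs without a uniform bound on a partition function.

**Lemma 6.** *There is $L=L(\sigma)$ such that, for all $0<\varepsilon\le1$ and $w_0\ge L$, some $w\in[w_0,Lw_0]$ satisfies*
$$\nu_\varepsilon\big(W>w,\ \langle q^2\rangle\le2/\varepsilon\big)\le e^{-4w}.$$

*Proof.* We have $\mathbb EW\lesssim(\varepsilon\sum c_k)^2\lesssim1$. The Cameron–Martin norm is $|f|_\varepsilon^2=\langle f^2+\varepsilon^2f'^2\rangle$, and $\langle f^4\rangle\lesssim\varepsilon^{-1}|f|_\varepsilon^4$. So the norm $W^{1/4}$ has Lipschitz constant $O(\varepsilon^{1/4})$.

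Gaussian concentration gives $\nu_\varepsilon(W>w)\le e^{-c\sqrt{w/\varepsilon}}$ for large $w$. This is at most $e^{-4w}$ when $w\le c_1/\varepsilon$.

Next let $\Pi$ project to $|k|\le N=c_2w$. If $\langle q^2\rangle\le2/\varepsilon$, Bernstein's inequality gives $W(\Pi q)\le CN\le w/16$ for small $c_2$. Then $W(q)>w$ forces $W((1-\Pi)q)>w/16$.

The seminorm $W((1-\Pi)q)^{1/4}$ has bounded mean and Lipschitz constant $O(\varepsilon^{-1/2}N^{-3/4})$. So this event has probability at most $e^{-c\varepsilon w^2}$, which is at most $e^{-4w}$ when $w\ge C_1/\varepsilon$.

Take $w=C_1/\varepsilon$ if $c_1/\varepsilon<w_0<C_1/\varepsilon$, and $w=w_0$ otherwise. ∎

**Proposition 7.** *Outside a set of $\nu_\varepsilon$-measure $O(\kappa^{-10})$, every $q$ with $\langle q^2\rangle\le2/\varepsilon$ satisfies*
$$\Psi_s\Phi^\kappa_tq\in\mathcal G(2)\qquad\text{for all }|s|,|t|\le t_*.$$

*Proof.* Take $w$ from Lemma 6 with $w_0=30\log\kappa$. Set
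$$\mathcal H(r)=\mathcal G(r)\cap\{W\le rw\}\cap\{\langle q^2\rangle\le2/\varepsilon\}.$$
Lemma 6 and Lemma 3 with $A=120L$ give
$$\nu_\varepsilon\big(\{\langle q^2\rangle\le2/\varepsilon\}\setminus\mathcal H(1)\big)\lesssim e^{-4w}. \tag{24}$$

By (14) and (16), while (G1) holds with $r=2$, both flows move $q$ with speed $O(\kappa^4)$ in $L^\infty$, modulo translation. A mass-preserving perturbation of size $O(\kappa^{-6})$ in $L^\infty$ takes $\mathcal H(1)$ into $\mathcal H(2)$, with room to spare in the conditions involving $r$. A continuity argument therefore gives
$$\Psi_s\Phi_t^\kappa\,\mathcal H(1)\subset\mathcal H(2)\qquad(|s|,|t|\le\kappa^{-10}). \tag{25}$$

Cover $[-t_*,t_*]^2$ by a grid of mesh $\kappa^{-10}$ containing the origin. Let $\mathcal B$ be the set of $q$ such that $\Psi_s\Phi_t^\kappa q\in\mathcal H(2)\setminus\mathcal H(1)$ at some grid point.

If $q\in\mathcal H(1)\setminus\mathcal B$, then (25) and induction along the grid place the orbit in $\mathcal H(1)$ at every grid point. It then lies in $\mathcal H(2)$ at every $(s,t)$. Finally, by Lemma 1 and (24),
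$$\nu_\varepsilon(\mathcal H(1)\cap\mathcal B)\le e^w\pi_\varepsilon(\mathcal B)\lesssim e^w\kappa^{20}\,\pi_\varepsilon(\mathcal H(2)\setminus\mathcal H(1))\lesssim\kappa^{20}e^{3w}e^{-4w}\le\kappa^{-10}.\qquad∎$$

## 7. Proof of the theorem

Write $\|\cdot\|_*$ for the norm of $C([-t_*,t_*];X)$.

**Convergence.** The mass $\langle\xi_\varepsilon^2\rangle$ has mean at most $3/(2\varepsilon)$ and variance $O(1/\varepsilon)$. So it exceeds $2/\varepsilon$ with probability $O(\varepsilon)$.

Apply Propositions 5 and 7 to $\Phi_t^{2\kappa}=\Psi_t\Phi_t^\kappa$, and sum over the scales $\kappa,2\kappa,4\kappa,\dots$. Lemma 2 identifies the limit, so
$$\mathbb P\big(\|u_\varepsilon-\Phi^\kappa\xi_\varepsilon\|_*>C\kappa^{-c}\big)\le C(\kappa^{-10}+\varepsilon). \tag{26}$$

Now fix $\kappa$. Consider two initial data $q,\tilde q$ whose $\Phi^\kappa$ orbits satisfy (G1), with $r=2$, for $|t|\le t_*$. By (2), their coefficients $\beta,\lambda_n$ differ by at most $C_\kappa\|q-\tilde q\|_\alpha$, and the fields $Y_{\mu_n}$ are Lipschitz on bounded subsets of $X$. By Gronwall's inequality, the orbits with the translations removed differ by at most $C_\kappa\|q-\tilde q\|_\alpha$.

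Translation acts uniformly continuously in $X$ on the set defined by (G1), because $\alpha<\frac12-\tau$. So $q\mapsto\Phi^\kappa q$ is uniformly continuous on such data.

Since $\xi_\varepsilon\to\xi$ in probability, Proposition 7 and (26) give
$$\limsup_{\varepsilon,\varepsilon'\to0}\mathbb P\big(\|u_\varepsilon-u_{\varepsilon'}\|_*>3C\kappa^{-c}\big)\lesssim\kappa^{-10}.$$
As $\kappa$ is arbitrary, $u_\varepsilon$ is Cauchy in probability, for every $t_*$. Its limit is almost surely a Borel function of $\xi$, which we call $(\Phi_t\xi)_t$. This proves part 1.

**Invariance.** Choose a dyadic $\kappa(\varepsilon)$ comparable to $\varepsilon^{-1/10}$, and put $\Theta^\varepsilon=\Phi^{\kappa(\varepsilon)}$. By (26), $\Theta^\varepsilon\xi_\varepsilon\to\Phi\xi$ in probability.

By Lemma 1, the law of $\Theta_t^\varepsilon\xi_\varepsilon$ has density
$$\exp\big(\pm[W(\Theta^\varepsilon_{-t}q)-W(q)]\big)$$
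with respect to $\nu_\varepsilon$. On the event of Proposition 7, the speed bound used for (25) gives
$$|W(\Theta_{-t}^\varepsilon q)^{1/4}-W(q)^{1/4}|\lesssim\varepsilon^{1/2}\kappa(\varepsilon)^4\to0.$$
Since $\mathbb EW\lesssim1$, the density tends to $1$ in probability. It is nonnegative with mean one, so it also tends to $1$ in $L^1$. Thus
$$\|\mathrm{law}(\Theta_t^\varepsilon\xi_\varepsilon)-\nu_\varepsilon\|_{TV}\to0. \tag{27}$$
As $\nu_\varepsilon$ converges weakly to white noise, part 2 follows.

**Stability and the group law.** We use the following observation. Let $\mathcal F_\varepsilon,\mathcal F$ be Borel maps into $C([-t_*,t_*];X)$ with $\mathcal F_\varepsilon(\xi_\varepsilon)\to\mathcal F(\xi)$ in probability. Suppose that $\eta_\varepsilon\to\eta$ in probability and $\|\mathrm{law}(\eta_\varepsilon)-\nu_\varepsilon\|_{TV}\to0$. Then $\mathcal F_\varepsilon(\eta_\varepsilon)\to\mathcal F(\eta)$ in probability.

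Indeed, given $\delta>0$, choose a continuous map $f$ with $\mathbb P(\|\mathcal F(\xi)-f(\xi)\|_*>\delta)<\delta$. Then
$$\limsup_{\varepsilon\to0}\mathbb P\big(\|\mathcal F_\varepsilon(\xi_\varepsilon)-f(\xi_\varepsilon)\|_*>2\delta\big)\le\delta.$$
The total variation hypothesis gives the same bound with $\eta_\varepsilon$ in place of $\xi_\varepsilon$. Moreover $f(\eta_\varepsilon)\to f(\eta)$ in probability, and $\eta$ has the law of $\xi$. The observation follows.

Taking $\mathcal F_\varepsilon$ to be the solution map of (1) proves part 4. Taking $\mathcal F_\varepsilon=\Theta^\varepsilon$ and $\eta_\varepsilon=\Theta^\varepsilon_t\xi_\varepsilon$, which (27) allows, gives
$$\Theta_{s+t}^\varepsilon\xi_\varepsilon=\Theta_s^\varepsilon\eta_\varepsilon\to\Phi_s\Phi_t\xi.$$
This proves part 3.

**Isospectrality.** The flows $\Theta^\varepsilon$ conserve $\Delta$, which is continuous on $X$ by (2). So $\Phi$ conserves it too.

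Suppose that $\Phi_t\xi=e^{-t\partial^3}\xi$ almost surely for each $t$. The support of the Gaussian pair $(\xi,e^{-t\partial^3}\xi)$ contains $(f,e^{-t\partial^3}f)$ for every mean-zero trigonometric polynomial $f$. So the Airy flow of each such $f$ would conserve $\Delta$. It would then conserve the energy $H$, which is a coefficient in the classical expansion of $P(z)$ at infinity. It would therefore conserve $\langle f^4\rangle$, which fails for $f=\cos2\pi x+\cos6\pi x$. This proves part 5. ∎

## References

1. J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, *Geom. Funct. Anal.* 3 (1993).
2. J. Bourgain, Periodic nonlinear Schrödinger equation and invariant measures, *Comm. Math. Phys.* 166 (1994).
3. B. Bringmann, R. Killip, M. Vişan, Global well-posedness for the fifth-order KdV equation in $H^{-1}(\mathbb R)$, arXiv:1912.01536.
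4. J. Forlano, A remark on the well-posedness of the modified KdV equation in $L^2$, arXiv:2205.13110.
5. B. Harrop-Griffiths, R. Killip, M. Vişan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$, *Forum Math. Pi* 12 (2024).
6. T. Kappeler, J.-C. Molnar, On the well-posedness of the defocusing mKdV equation below $L^2$, *SIAM J. Math. Anal.* 49 (2017).
7. T. Kappeler, P. Topalov, Global well-posedness of mKdV in $L^2(\mathbb T,\mathbb R)$, *Comm. Partial Differential Equations* 30 (2005).
8. R. Killip, J. Murphy, M. Vişan, Invariance of white noise for KdV on the line, *Invent. Math.* 222 (2020).
9. R. Killip, M. Vişan, KdV is well-posed in $H^{-1}$, *Ann. of Math.* 190 (2019).
10. R. Killip, M. Vişan, X. Zhang, Low regularity conservation laws for integrable PDE, *Geom. Funct. Anal.* 28 (2018).
11. L. Molinet, Sharp ill-posedness results for the KdV and mKdV equations on the torus, *Adv. Math.* 230 (2012).
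12. L. Molinet, D. Pilod, S. Vento, On unconditional well-posedness for the periodic modified Korteweg–de Vries equation, *J. Math. Soc. Japan* 71 (2019).
13. T. Oh, Invariance of the white noise for KdV, *Comm. Math. Phys.* 292 (2009).
14. T. Oh, J. Quastel, B. Valkó, Interpolation of Gibbs measures with white noise for Hamiltonian PDE, arXiv:1005.3957.
15. T. Oh, N. Tzvetkov, Y. Wang, Solving the 4NLS with white noise initial data, arXiv:1902.06169.
16. J. Quastel, B. Valkó, KdV preserves white noise, *Comm. Math. Phys.* 277 (2008).
17. C. Remling, Toda maps, cocycles, and canonical systems, *J. Spectr. Theory* 9 (2019).
18. Cubic NLS on the circle with white-noise initial data: a strong solution, arXiv:2612.12903.
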